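\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Firey's question and combinations of area measures]
{On Firey's question and linear combinations of area measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

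\begin{abstract}
We show that a non-trivial real linear combination of area measures
\[
\sum_{j=1}^n\alpha_jS_j(K,\cdot)
\]
determines every convex body $K\subset\bbR^{n+1}$ up to translation if and
only if, up to a common sign, the sequence
$(\alpha_1,2\alpha_2,\ldots,n\alpha_n)$ is non-negative, log-concave and has
no internal zeros. No regularity of $K$ is assumed. This answers Firey's
uniqueness question for kinematic measures for all convex bodies and in all
dimensions. For all other coefficients, uniqueness fails already among
origin-symmetric real-analytic bodies of positive curvature.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq2$. We write $\bbB$ for the unit ball of $\bbR^{n+1}$ and
$(\Sn,\bar g,\bar\nabla)$ for the round unit sphere, with volume form
$d\sigma$. Compact convex sets are always non-empty, and those with interior
points are called convex bodies. A compact convex set $K$ has a support
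function $h_K$ and area measures $S_0(K,\cdot)=\sigma$,
$S_1(K,\cdot),\ldots,S_n(K,\cdot)$ on $\Sn$.

For $f\in C^2(\Sn)$, we regard
\[
\tau[f]:=\bar\nabla^2f+f\bar g
\]
as a self-adjoint endomorphism of $T\Sn$. Suppose that $K$ is of class
$C^2_+$, that is, $\partial K$ is $C^2$ with positive principal curvatures.
Then the eigenvalues of $\tau[h_K]$ are the principal radii of curvature, and
$S_j(K,\cdot)$ has density $E_j(\tau[h_K])$. Here $E_j$ is the $j$-th
elementary symmetric function of the eigenvalues, scaled so that $E_j(I)=1$.
Given $\alpha=(\alpha_1,\ldots,\alpha_n)\in\bbR^n$, put
\[
S_\alpha(K,\cdot):=\sum_{j=1}^n\alpha_jS_j(K,\cdot),
\qquad
\cF_\alpha:=\sum_{j=1}^n\alpha_jE_j.
\]

By the Alexandrov--Fenchel--Jessen theorem, each single area measure of
positive order determines a convex body up to translation. Linear combinations
appear in Firey's work on kinematic measures \cite{Firey74}, which was
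continued by Schneider \cite{Schneider75,Schneider76}. Let $P$ be a convex
body with quermassintegrals $W_i(P)$, let $\nu$ be the Haar probability measure
on $SO(n+1)$, and let $1\leq k\leq n$. The rotation formula
\cite[Thm.~4.4.6]{Schneider14} gives
\begin{equation}
\begin{split}
\mu_k(K,P,\cdot)
&:=\frac{|\Sn|}{n+1}\int_{SO(n+1)}S_k(K+\mathfrak gP,\cdot)\,d\nu(\mathfrak g)\\
&=\sum_{j=0}^k\binom kjW_{n+1-k+j}(P)\,S_j(K,\cdot).
\end{split}
\label{eq:kinematic}
\end{equation}
Firey \cite{FireyICM74} raised the following problem.

\begin{question}
Let $P$ be fixed. Is a convex body $K$ determined, up to translation, by
$\mu_n(K,P,\cdot)$?
\end{question}

More generally, one asks for which $\alpha$ the identity
\begin{equation}
S_\alpha(K,\cdot)=S_\alpha(L,\cdot)
\label{eq:main}
\end{equation}
implies that $K$ and $L$ are translates; see \cite[p.~454]{Schneider14} and
\cite{Ivaki23}. For $n=2$ and non-negative coefficients, Schneider
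\cite{Schneider76} proved uniqueness for general convex bodies, the smooth case
being a consequence of a theorem of Alexandrov. Ivaki \cite{Ivaki23} treated
the even isotropic case in all dimensions.

Recall that a non-negative sequence $(c_1,\ldots,c_n)$ is log-concave if
$c_j^2\geq c_{j-1}c_{j+1}$ for $2\leq j\leq n-1$. It has no internal zeros if
its positive entries are consecutive. The closest earlier result is due to
Cabezas-Moreno \cite[Thm.~1.1]{CM}, who proved uniqueness in \eqref{eq:main}
when $K$ and $L$ are of class $C^2_+$ and $\alpha\neq0$ is non-negative,
log-concave and has no internal zeros. This settled Firey's question in the
$C^2_+$ class. The proof relies on the equality case of an inequality of
Ross--S\"u{\ss}--Wannerer \cite[Thm.~8.8]{RSW}, which is established there for
bodies of class $C^2_+$.

We remove the regularity assumption and find the exact condition on the
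coefficients. Call $\alpha$ \emph{admissible} if
$\alpha\in\bbR^n_{\geq0}\setminus\{0\}$ and the sequence
\[
(\alpha_1,2\alpha_2,\ldots,n\alpha_n)
\]
is log-concave and has no internal zeros. The inequalities in question read
\[
\alpha_j^2\geq\Bigl(1-\frac1{j^2}\Bigr)\alpha_{j-1}\alpha_{j+1},
\qquad 2\leq j\leq n-1,
\]
so they are weaker than log-concavity of $\alpha$.

\begin{thm}
\label{thm:main}
Let $\alpha\in\bbR^n\setminus\{0\}$ and $p:=\min\{j:\alpha_j\neq0\}$.
\begin{enumerate}
\item[(a)] Suppose that $\alpha$ or $-\alpha$ is admissible. If
$K,L\subset\bbR^{n+1}$ are compact convex sets of dimension at least $p+1$
satisfying \eqref{eq:main}, then $K=L+v$ for some $v\in\bbR^{n+1}$.
\item[(b)] Suppose that neither $\alpha$ nor $-\alpha$ is admissible. Then
\eqref{eq:main} holds for two distinct origin-symmetric convex bodies with
real-analytic boundaries and positive principal curvatures.
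\end{enumerate}
\end{thm}

Distinct origin-symmetric bodies are never translates. Hence the uniqueness
problem has the same answer for arbitrary convex bodies, for bodies of class
$C^2_+$, and for analytic ones. For $p\geq2$ the dimension bound in (a) cannot
be lowered, since two sets of equal $p$-volume in a common $p$-dimensional
subspace satisfy \eqref{eq:main}.

As an example, in $\bbR^4$ the measure $S_1+tS_2+S_3$ determines convex bodies
up to translation precisely when $t\geq\sqrt3/2$. The result of \cite{CM}
covers $t\geq1$ in the $C^2_+$ class. In particular, for $n\geq3$ even strict
positivity of all the coefficients does not guarantee uniqueness.

In \eqref{eq:kinematic} the term $j=0$ does not depend on $K$. The remaining
coefficients satisfy
\[
j\alpha_j=k\binom{k-1}{j-1}W_{n+1-k+j}(P)>0,\qquad 1\leq j\leq k,
\]
and vanish for $j>k$. Binomial coefficients and quermassintegrals are both
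log-concave, so $\alpha$ is admissible, and Firey's question has an affirmative
answer.

\begin{cor}
Let $K,L,P\subset\bbR^{n+1}$ be arbitrary convex bodies and $1\leq k\leq n$.
If $\mu_k(K,P,\cdot)=\mu_k(L,P,\cdot)$, then $K$ and $L$ are translates.
\end{cor}

The proof of (a) has two ingredients. In Section~\ref{sec:AF} we consider the
bilinear form associated with the linearization of $S_\alpha$ at an arbitrary
compact convex set. An explicit summation by parts shows that it has at most
one positive direction, and reduces the equality case to that of a single mixed
volume. In Section~\ref{sec:uniqueness} we join $L$ to $K$ by a curve of
Minkowski combinations along which $S_p$ turns out to be constant. The only
deep results used are the classical Alexandrov--Fenchel inequality and the
Alexandrov--Fenchel--Jessen theorem.

Part (b) is proved in Section~\ref{sec:nonuniqueness}. There we produce a
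second positive eigenvalue of the linearized operator and apply a bifurcation
argument. Section~\ref{sec:kernel} shows that admissibility is also the exact
condition for the description of the kernel obtained in \cite[Sec.~5]{CM}.

\section{Mixed volumes and the Alexandrov--Fenchel inequality}

Our reference for this section is \cite{Schneider14}.

\subsection{Mixed volumes}

Let $\cD$ be the vector space of differences of support functions on $\Sn$.
It contains $C^\infty(\Sn)$ and is therefore dense in $C(\Sn)$. We identify a
compact convex set with its support function and extend the mixed volume $V$
to a symmetric multilinear form on $\cD$. The symbol $M[j]$ stands for $j$
copies of $M$. For $u\in\cD$,
\begin{equation}
V(u,M[j],\bbB[n-j])=\frac1{n+1}\int_{\Sn}u\,dS_j(M,\cdot).
\label{eq:area-mixed}
\end{equation}
Mixed volumes of compact convex sets are non-negative and continuous. Such a
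mixed volume is positive exactly when one can choose a segment in each of the
sets so that the directions are linearly independent
\cite[Thm.~5.1.8]{Schneider14}.

For a compact convex set $M$, for $u,v\in\cD$ and $1\leq j\leq n$, define
\begin{equation}
\begin{split}
Q_{j,M}(u,v)&:=V(u,v,M[j-1],\bbB[n-j]),\\
\cV_{\alpha,M}(u,v)&:=\sum_{j=1}^nj\alpha_jQ_{j,M}(u,v).
\end{split}
\label{eq:forms}
\end{equation}

\subsection{Two classical theorems}

The Alexandrov--Fenchel inequality \cite[Thm.~7.3.1]{Schneider14} gives
$Q_{j,M}(K,L)^2\geq Q_{j,M}(K,K)Q_{j,M}(L,L)$ for all compact convex sets
$K,L,M$. We need it in the following well-known form.

\begin{lemma}
\label{lem:AF}
Let $\dim M\geq j+1$, and let $w\in\cD$ satisfy $Q_{j,M}(w,M)=0$. Then
$Q_{j,M}(w,w)\leq0$. If equality holds, then $Q_{j,M}(w,u)=0$ for all
$u\in\cD$.
\end{lemma}

\begin{proof}
Write $Q=Q_{j,M}$. We claim that $Q(w,M)^2\geq Q(w,w)Q(M,M)$ for every
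$w\in\cD$. If $w$ and $h_M$ are smooth and $\tau[h_M]>0$, apply the
Alexandrov--Fenchel inequality to the support functions $w+th_M$ and $h_M$,
with $t$ large; the terms involving $t$ cancel. The general case follows by
approximating $M$ and the two sets defining $w$.

Since $Q(M,M)>0$, the form $Q$ is negative semidefinite on the hyperplane
$\{u:Q(u,M)=0\}$. By the Cauchy--Schwarz inequality, a null vector $w$ in this
hyperplane is $Q$-orthogonal to the hyperplane. It is also $Q$-orthogonal to
$h_M$, and hence to all of $\cD$.
\end{proof}

The second result is the Alexandrov--Fenchel--Jessen theorem; see
\cite[Sec.~8.1]{Schneider14}.

\begin{thm}
\label{thm:AFJ}
Let $1\leq p\leq n$. Two compact convex sets in $\bbR^{n+1}$ of dimension at
least $p+1$ with the same $p$-th area measure are translates.
\end{thm}

\subsection{The linearized operator}

For $h\in C^\infty(\Sn)$, not necessarily a support function, let
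\[
\cL_\alpha(h)[\psi]
:=\frac{d}{dt}\Big|_{t=0}\cF_\alpha(\tau[h+t\psi])
=\cF_\alpha^{ij}(\tau[h])\,\tau[\psi]_{ij}.
\]
The tensor $\cF_\alpha^{ij}(\tau[h])$ is a linear combination of the Newton
tensors of the Codazzi tensor $\tau[h]$, so it is divergence-free; see
\cite[Lem.~18.30]{ACGL20}. Thus
\begin{equation}
\cL_\alpha(h)[\psi]
=\bar\nabla_i\bigl(\cF_\alpha^{ij}\bar\nabla_j\psi\bigr)
+\bigl(\tr\cF_\alpha^{ij}\bigr)\psi
\label{eq:divergence}
\end{equation}
is formally self-adjoint. If $h=h_M$ and $\tau[h]>0$, differentiation of
\eqref{eq:area-mixed} gives, for smooth $u$ and $v$,
\begin{equation}
\int_{\Sn}u\,\cL_\alpha(h_M)[v]\,d\sigma=(n+1)\cV_{\alpha,M}(u,v).
\label{eq:L-V}
\end{equation}

\section{Log-concavity and the equality case}
\label{sec:AF}

The inequality in the next proposition can also be deduced from
\cite[Thm.~8.8]{RSW}. Indeed, for admissible $\alpha$ the polynomial
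$\sum_j j\alpha_jx^{j-1}z^{n-j}$ is dually Lorentzian, by
\cite[Ex.~2.26]{BrandenHuh}; this polynomial is used in \cite[Sec.~5]{CM}.
Related results for P\'olya frequency sequences appear in \cite[Sec.~9]{RT}.
Our purpose in giving a direct proof is to obtain the equality statement
without regularity assumptions.

\begin{prop}
\label{prop:key}
Let $\alpha$ be admissible, with $\{j:\alpha_j>0\}=\{p,\ldots,q\}$, and let $M$
be a compact convex set of dimension at least $q+1$. If $w\in\cD$ and
$\cV_{\alpha,M}(w,M)=0$, then
\[
\cV_{\alpha,M}(w,w)\leq0.
\]
Equality holds if and only if $Q_{j,M}(w,u)=0$ for all $u\in\cD$ and all
$p\leq j\leq q$.
\end{prop}

\begin{proof}
Abbreviate $c_j:=j\alpha_j$ and $Q_j:=Q_{j,M}$, and set
\[
m_j:=V(M[j],\bbB[n+1-j]),
\qquad
\ell_j:=V(w,M[j],\bbB[n-j]).
\]
Then $m_j>0$ for $0\leq j\leq q+1$, and
\begin{gather*}
Q_j(\bbB,\bbB)=m_{j-1},\qquad Q_j(\bbB,M)=m_j,\qquad Q_j(M,M)=m_{j+1},\\
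Q_j(w,\bbB)=\ell_{j-1},\qquad Q_j(w,M)=\ell_j.
\end{gather*}
Define
\[
t_j:=\frac1{m_{j+1}}\sum_{i=p}^jc_i\ell_i,\qquad p-1\leq j\leq q.
\]
We have $t_{p-1}=0$, and the hypothesis on $w$ says that $t_q=0$. For
$p\leq j\leq q$, put
\[
z_j:=\frac{t_jh_M-t_{j-1}h_{\bbB}}{c_j}.
\]
Then
\[
Q_j(z_j,M)=\frac{t_jm_{j+1}-t_{j-1}m_j}{c_j}=\ell_j=Q_j(w,M),
\]
so Lemma~\ref{lem:AF} gives
\begin{equation}
Q_j(w-z_j,w-z_j)\leq0.
\label{eq:each}
\end{equation}
The mixed terms telescope:
\[
\sum_{j=p}^qc_jQ_j(w,z_j)=\sum_{j=p}^q(t_j\ell_j-t_{j-1}\ell_{j-1})=0.
\]
Consequently,
\begin{equation}
\cV_{\alpha,M}(w,w)=\sum_{j=p}^qc_jQ_j(w-z_j,w-z_j)-T,
\label{eq:identity}
\end{equation}
where
\[
T:=\sum_{j=p}^qc_jQ_j(z_j,z_j)
=\sum_{j=p}^q\frac{t_j^2m_{j+1}-2t_{j-1}t_jm_j+t_{j-1}^2m_{j-1}}{c_j}.
\]

We claim that $T\geq0$, with equality only if all $t_j$ vanish. This is clear
for $p=q$. For $p<q$, collect the terms containing each $m_j$:
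\begin{equation}
T=\frac{m_pt_p^2}{c_{p+1}}
+\sum_{j=p+1}^{q-1}m_j
\left(\frac{t_{j-1}^2}{c_{j-1}}-\frac{2t_{j-1}t_j}{c_j}
+\frac{t_j^2}{c_{j+1}}\right)
+\frac{m_qt_{q-1}^2}{c_{q-1}}.
\label{eq:T}
\end{equation}
Each bracket is non-negative because $c_j^2\geq c_{j-1}c_{j+1}$. If $T=0$, the
first term gives $t_p=0$. The brackets then give, one after another,
$t_{p+1}=\cdots=t_{q-1}=0$. This proves the claim.

The inequality now follows from \eqref{eq:each} and \eqref{eq:identity}. In
the case of equality, $T=0$ and \eqref{eq:each} is an equality for every $j$.
Hence $z_j=0$ and $Q_j(w,M)=Q_j(w,w)=0$, and Lemma~\ref{lem:AF} shows that
$Q_j(w,\cdot)=0$. The converse is immediate.
\end{proof}

\section{Proof of uniqueness}
\label{sec:uniqueness}

We prove a Minkowski-type inequality that is stronger than
Theorem~\ref{thm:main}(a). It shows that \eqref{eq:main} needs to be tested
only against $h_K$ and $h_L$. Following a level curve of one component of a
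planar map is a familiar device in global univalence theorems; compare
\cite{GN}.

\begin{thm}
\label{thm:Minkowski}
Let $\alpha$ be admissible, let $p:=\min\{j:\alpha_j>0\}$, and let $K,L$ be
compact convex sets of dimension at least $p+1$. If
\begin{equation}
\int_{\Sn}h_K\,dS_\alpha(K,\cdot)=\int_{\Sn}h_K\,dS_\alpha(L,\cdot),
\label{eq:normalization}
\end{equation}
then
\begin{equation}
\int_{\Sn}h_L\,dS_\alpha(K,\cdot)\geq\int_{\Sn}h_L\,dS_\alpha(L,\cdot),
\label{eq:Minkowski}
\end{equation}
with equality if and only if $K$ and $L$ are translates.
\end{thm}

\begin{proof}
For $x,y\geq0$, write $M=xK+yL$ and consider the polynomial
\[
f(x,y):=\sum_{j=1}^n\frac{\alpha_j}{j+1}V(M[j+1],\bbB[n-j]).
\]
By \eqref{eq:area-mixed},
\[
f_x=\frac1{n+1}\int_{\Sn}h_K\,dS_\alpha(M,\cdot),
\qquad
f_y=\frac1{n+1}\int_{\Sn}h_L\,dS_\alpha(M,\cdot).
\]
Thus \eqref{eq:normalization} reads $f_x(1,0)=f_x(0,1)$, and
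\eqref{eq:Minkowski} reads $f_y(1,0)\geq f_y(0,1)$.

Let $d:=\dim(K+L)\geq p+1$. The terms of $f$ with $j\geq d$ vanish
identically. Replacing these $\alpha_j$ by zero changes neither $f$ nor $p$,
and preserves admissibility. We may therefore assume that
Proposition~\ref{prop:key} applies to $M$ whenever $x,y>0$.

The second derivatives of $f$ are
\[
f_{xx}=\cV_{\alpha,M}(K,K),\qquad
f_{xy}=\cV_{\alpha,M}(K,L),\qquad
f_{yy}=\cV_{\alpha,M}(L,L).
\]
They are positive for $x,y\geq0$ with $(x,y)\neq(0,0)$. Indeed, $K$, $L$ and
$M$ have dimension at least $p+1$, so the term $j=p$ is positive. By
Proposition~\ref{prop:key}, the Hessian of $f$ is not positive definite at any
point with $x,y>0$. Hence
\begin{equation}
f_{xy}^2\geq f_{xx}f_{yy}\qquad\text{for }x,y>0.
\label{eq:hessian}
\end{equation}

Let $c:=f_x(1,0)=f_x(0,1)$. Since $f_x$ is strictly increasing in each
variable, we have $f_x(x,0)\leq c\leq f_x(x,1)$ for $0\leq x\leq1$, with strict
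inequalities for $0<x<1$. So there is a unique $y(x)\in[0,1]$ with
$f_x(x,y(x))=c$. The function $y$ is continuous on $[0,1]$, with $y(0)=1$ and
$y(1)=0$. On $(0,1)$ it is positive and smooth, with $y'=-f_{xx}/f_{xy}$.
By \eqref{eq:hessian},
\begin{equation}
\frac{d}{dx}f_y(x,y(x))=\frac{f_{xy}^2-f_{xx}f_{yy}}{f_{xy}}\geq0.
\label{eq:monotone}
\end{equation}
This proves \eqref{eq:Minkowski}.

Suppose that equality holds in \eqref{eq:Minkowski}. Then \eqref{eq:monotone}
is an equality for every $x\in(0,1)$. Set
\[
M_x:=xK+y(x)L,
\qquad
w_x:=\frac{d}{dx}h_{M_x}=h_K+y'(x)h_L.
\]
Both $f_x$ and $f_y$ are constant along the curve, so
\[
\cV_{\alpha,M_x}(w_x,K)=\cV_{\alpha,M_x}(w_x,L)=0.
\]
It follows that $\cV_{\alpha,M_x}(w_x,M_x)=\cV_{\alpha,M_x}(w_x,w_x)=0$. The
equality case of Proposition~\ref{prop:key} now yields, for every $u\in\cD$,
\[
\frac{d}{dx}V(u,M_x[p],\bbB[n-p])=p\,Q_{p,M_x}(w_x,u)=0.
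\]
Since $M_0=L$ and $M_1=K$, formula \eqref{eq:area-mixed} and the density of
$\cD$ give $S_p(K,\cdot)=S_p(L,\cdot)$. By Theorem~\ref{thm:AFJ}, $K$ and $L$
are translates. Conversely, translates have the same area measures and so give
equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume that $\alpha$ is admissible. Identity \eqref{eq:main} implies
both \eqref{eq:normalization} and equality in \eqref{eq:Minkowski}, so
Theorem~\ref{thm:Minkowski} applies.
\end{proof}

\section{Non-uniqueness}
\label{sec:nonuniqueness}

To allow coefficients of both signs, we work with $u=h_K-\rho$ for a constant
$\rho\geq0$ to be chosen in Section~\ref{sec:proof-b}. Given
$\beta\in\bbR^n_{\geq0}\setminus\{0\}$, we say that $(\beta,\rho)$ is
\emph{non-unique} if there are distinct even real-analytic functions $u_1,u_2$
on $\Sn$ such that
\[
\tau[u_1]>-\rho I,\qquad \tau[u_2]>-\rho I,\qquad
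\cF_\beta(\tau[u_1])=\cF_\beta(\tau[u_2]).
\]

\subsection{Invariant functions}

Let $n+1=a+b$ with $a,b\geq2$, and let $G:=O(a)\times O(b)$. Write points of
$\Sn$ as
\[
(\xi\cos\theta,\eta\sin\theta),\qquad
\xi\in\bbS^{a-1},\quad\eta\in\bbS^{b-1},\quad0\leq\theta\leq\pi/2.
\]
A $G$-invariant function is even and depends only on $\theta$. On such
functions, $d\sigma$ is a constant multiple of $\omega\,d\theta$, where
\[
\omega:=\cos^{a-1}\theta\,\sin^{b-1}\theta.
\]
For smooth invariant $u$, the eigenvalues of $\tau[u]$ are
\begin{equation}
\lambda=u''+u,\qquad r=u-u'\tan\theta,\qquad s=u+u'\cot\theta,
\label{eq:radii}
\end{equation}
extended continuously to the endpoints. They have multiplicities $1$, $a-1$
and $b-1$, and they belong to the $\theta$-, $\xi$- and $\eta$-directions,
respectively. Note that
\begin{equation}
\lambda-r=-r'\cot\theta.
\label{eq:codazzi}
\end{equation}

The eigenvalue of $\cF_\beta^{ij}(\tau[u])$ in the direction $\partial_\theta$
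is $A:=\partial\cF_\beta/\partial\lambda$. For
$\beta\in\bbR^n_{\geq0}\setminus\{0\}$, this is a non-zero polynomial in $r$
and $s$ with non-negative coefficients. Thus $A>0$ whenever $r,s>0$, whatever
the sign of $\lambda$. By \eqref{eq:divergence}, for invariant $\psi$ and
$0<\theta<\pi/2$,
\begin{equation}
\cL_\beta(u)[\psi]=\frac1\omega(\omega A\psi')'
+\bigl(\tr\cF_\beta^{ij}\bigr)\psi.
\label{eq:SL}
\end{equation}

\subsection{A bifurcation lemma}

The next lemma is an instance of bifurcation from a simple eigenvalue, in the
spirit of \cite{CR}. We include the proof because we assume neither
transversality of the crossing nor ellipticity along the orbits.

\begin{lemma}
\label{lem:bifurcation}
Let $\beta\in\bbR^n_{\geq0}\setminus\{0\}$ and $\rho\geq0$. Let $u$ be smooth
and $G$-invariant, with $\tau[u]>-\rho I$ and with $r,s>0$ on $[0,\pi/2]$.
Suppose that the quadratic form
\begin{equation}
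\psi\mapsto\int_{\Sn}\psi\,\cL_\beta(u)[\psi]\,d\sigma
\label{eq:quadratic}
\end{equation}
is positive definite on a two-dimensional space of smooth $G$-invariant
functions. Then $(\beta,\rho)$ is non-unique.
\end{lemma}

\begin{proof}
The hypotheses are stable under small invariant $C^2$ perturbations of $u$.
After truncating its expansion in spherical harmonics, we may assume that $u$
is real-analytic. For $t\in[0,1]$, put
\[
u_t:=1-t+tu,\qquad \cL_t:=\cL_\beta(u_t).
\]
Each $u_t$ satisfies $\tau[u_t]>-\rho I$ and $r,s>0$, and hence $A>0$.

We first restore ellipticity, by the usual device for transversally elliptic
operators. Let $\Delta_G:=\sum_kZ_k^2$, where the $Z_k$ generate the rotations
in the coordinate planes of $\bbR^a$ and of $\bbR^b$. This operator is formally
self-adjoint, commutes with $G$, and annihilates invariant functions. Its
symbol $\sum_k\langle Z_k,\zeta\rangle^2$ vanishes only for $\zeta$ normal to
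an orbit. Every unit normal to an orbit, singular orbits included, equals
$\pm\partial_\theta$ for suitable $\xi$ and $\eta$. On such a vector the symbol
of $\cL_t$ is $A>0$. By compactness, there is $N>0$ such that
$\cL_t+N\Delta_G$ is elliptic for all $t\in[0,1]$.

Let $X$ and $Y$ be the spaces of invariant functions in $C^{2,1/2}(\Sn)$ and
$C^{0,1/2}(\Sn)$. Since $\cL_t=\cL_t+N\Delta_G$ on $X$, the Fredholm
alternative holds for $\cL_t\colon X\to Y$. Moreover, on invariant functions
$\cL_t$ has a discrete spectrum $\Lambda_1(t)\geq\Lambda_2(t)\geq\cdots$, with
smooth eigenfunctions. All these eigenvalues are simple. Indeed, if $\psi$ and
$\chi$ belong to the same eigenvalue, then $\omega A(\psi\chi'-\chi\psi')$ is
constant by \eqref{eq:SL}. It tends to zero as $\theta\to0$, so $\psi$ and
$\chi$ are linearly dependent. Hence $\Lambda_2(t)$ is continuous in $t$, and
we can choose corresponding $L^2$-normalized eigenfunctions $\psi_t\in X$
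continuously in $t$.

The operator $\cL_0$ is a positive multiple of $\bar\Delta+n$, and invariant
functions are even. Therefore $\Lambda_2(0)<0$. By the min--max principle and
the hypothesis on \eqref{eq:quadratic}, $\Lambda_2(1)>0$.

Consider the following system for $(\psi,\Lambda)\in X\times\bbR$, which
depends polynomially on the unknowns and on the parameters $t,\varepsilon$:
\begin{equation}
\int_0^1\cL_\beta(u_t+\kappa\varepsilon\psi)[\psi]\,d\kappa=\Lambda\psi,
\qquad
\int_{\Sn}\psi^2\,d\sigma=1.
\label{eq:system}
\end{equation}
For $\varepsilon=0$ it is solved by $(\psi_t,\Lambda_2(t))$. The linearization
at this solution is
\[
(\dot\psi,\dot\Lambda)\mapsto
\Bigl((\cL_t-\Lambda_2(t))\dot\psi-\dot\Lambda\psi_t,\;
2\int_{\Sn}\psi_t\dot\psi\,d\sigma\Bigr).
\]
It is an isomorphism from $X\times\bbR$ onto $Y\times\bbR$, because
$\Lambda_2(t)$ is simple. By the implicit function theorem and the compactness
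of $[0,1]$, these solutions extend to a continuous family
$(\psi_{t,\varepsilon},\Lambda_{t,\varepsilon})$ for $t\in[0,1]$ and small
$\varepsilon\geq0$.

For small $\varepsilon>0$ we have
$\Lambda_{0,\varepsilon}<0<\Lambda_{1,\varepsilon}$. Choose $t$ with
$\Lambda_{t,\varepsilon}=0$, and put
$v:=u_t+\varepsilon\psi_{t,\varepsilon}\neq u_t$. By \eqref{eq:system},
\[
\cF_\beta(\tau[v])+N\Delta_Gv=\cF_\beta(\tau[v])=\cF_\beta(\tau[u_t]).
\]
If $\varepsilon$ is small enough, then $\tau[v]>-\rho I$, and the operator on
the left is elliptic at $v$. Its coefficients and the right-hand side are
real-analytic. Hence $v$ is smooth by Schauder theory, and real-analytic by
the analyticity theorem for nonlinear elliptic equations \cite{Morrey}. The
functions $u_t$ and $v$ form the required pair.
\end{proof}

\subsection{Two sources of a second positive eigenvalue}

\begin{lemma}
\label{lem:nonadmissible}
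If $\beta\in\bbR^n_{\geq0}\setminus\{0\}$ is not admissible, then
$(\beta,\rho)$ is non-unique for every $\rho\geq0$.
\end{lemma}

\begin{proof}
Put $c_j:=j\beta_j$. There is $a\in\{2,\ldots,n-1\}$ with $c_{a+1}>0$ for which
one of the following holds:
\begin{enumerate}
\item[(i)] $c_a^2<c_{a-1}c_{a+1}$;
\item[(ii)] $c_i>0$ and $c_{i+1}=\cdots=c_a=0$ for some $1\leq i<a$.
\end{enumerate}
Let $b:=n+1-a$, and let $D$ be the unit ball of $\bbR^a\times\{0\}$. The
numbers $d_j:=V(D[j],\bbB[n+1-j])$ are positive for $j\leq a$ and zero for
$j>a$. For $R>0$, the Gram matrix of $\cV_{\beta,RD}$ on the pair $\bbB,D$ has
the entries
\begin{align*}
\cV_{\beta,RD}(\bbB,\bbB)&=\sum_{j\leq a+1}c_jd_{j-1}R^{j-1},\\
\cV_{\beta,RD}(\bbB,D)&=\sum_{j\leq a}c_jd_jR^{j-1},\\
\cV_{\beta,RD}(D,D)&=\sum_{j\leq a-1}c_jd_{j+1}R^{j-1}.
\end{align*}
Its determinant is a polynomial in $R$ with leading term
\[
(c_{a-1}c_{a+1}-c_a^2)\,d_a^2R^{2a-2}
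\qquad\text{or}\qquad
c_ic_{a+1}d_{i+1}d_aR^{a+i-1},
\]
in cases (i) and (ii), respectively. We can therefore fix $R$ so that the
matrix is positive definite.

By continuity, the matrix stays positive definite if $D$ is replaced throughout
by the ellipsoid with support function
$h=(\cos^2\theta+\delta\sin^2\theta)^{1/2}$, for small $\delta>0$. Set $u:=Rh$,
so that $\tau[u]>0$. By \eqref{eq:L-V}, the form \eqref{eq:quadratic} is
positive definite on the span of $1$ and $h$. Now apply
Lemma~\ref{lem:bifurcation}.
\end{proof}

The second construction is needed only when $\alpha$ has entries of both signs.
It exploits the fact that $u$ need not be a support function when $\rho>0$.

\begin{lemma}
\label{lem:degenerate}
If $\beta\in\bbR^n_{\geq0}\setminus\{0\}$ and $\beta_1=\beta_2=0$, then
$(\beta,\rho)$ is non-unique for every $\rho>0$.
\end{lemma}

\begin{proof}
Necessarily $n\geq3$. Take $a=n-1$ and $b=2$, so that $s$ has multiplicity one.
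Let $g$ be a smooth even convex function on $\bbR$ with $g(t)=|t|$ for
$|t|\geq1$. The function $u_0:=\cos\theta\,g(\tan\theta)$ equals $\sin\theta$
for $\theta\geq\pi/4$, and it is smooth on $\Sn$. With $t=\tan\theta$, its
eigenvalues \eqref{eq:radii} are
\[
\lambda=\frac{g''(t)}{\cos^3\theta},\qquad
r=\frac{g(t)-tg'(t)}{\cos\theta},\qquad
s=\frac{g'(t)}{\sin\theta}.
\]
All three are non-negative; note that $g-tg'$ is non-increasing on
$[0,\infty)$ and vanishes for $t\geq1$.

Fix disjoint compact non-degenerate intervals $J_1,J_2\subset(\pi/4,\pi/2)$.
Let $\gamma$ be a smooth non-increasing function on $[0,\pi/2]$ such that
$\gamma'$ is supported in $J_1\cup J_2$ and is not identically zero on either
interval. Put $u:=\gamma u_0$. On $[0,\pi/4]$, $u$ is a constant multiple of
$u_0$. On $[\pi/4,\pi/2]$, it has
\[
r=-\frac{\gamma'\sin^2\theta}{\cos\theta},
\qquad
s=\frac{\gamma}{\sin\theta}+\gamma'\cos\theta.
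\]
We take $\gamma$ so close to $1$ in $C^2$ that $\tau[u]>-\rho I$ and
$r,s\geq0$ everywhere. Write $\cL:=\cL_\beta(u)$. For $\theta>\pi/4$ outside
$J_1\cup J_2$, we have $\lambda=r=0$, so $\tau[u]$ has rank one. Since
$\beta_1=\beta_2=0$, all coefficients of $\cL$ vanish there.

Choose smooth functions $\psi_1,\psi_2$ of $\theta$, with disjoint supports in
$(\pi/4,\pi/2)$, such that $\psi_i=\sin\theta$ near $J_i$. Then $\cL[\psi_i]$
is supported in $J_i$. To compute it, put $\varphi(t):=\sum_j\beta_jt^j$. Since
$\tau[u]-rI$ has rank at most two,
\[
\cF_\beta(\tau[u])=\varphi(r)+\frac{\varphi'(r)}n(\lambda+s-2r)
+\frac{\varphi''(r)}{n(n-1)}(\lambda-r)(s-r).
\]
The only non-zero eigenvalue of $\tau[\sin\theta]$ is $1/\sin\theta$, in the
$\eta$-direction. Thus $\psi_i\cL[\psi_i]=\partial\cF_\beta/\partial s$ on
$J_i$. Using \eqref{eq:codazzi}, we find on $J_i$ that
\begin{align*}
\omega\,\psi_i\cL[\psi_i]
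&=\cos^{n-2}\theta\,\sin\theta
\left(\frac{\varphi'(r)}n-\frac{\varphi''(r)\,r'\cot\theta}{n(n-1)}\right)\\
&=-\frac1{n(n-1)}\frac{d}{d\theta}\bigl(\varphi'(r)\cos^{n-1}\theta\bigr).
\end{align*}
The function $\varphi'(r)$ vanishes at both ends of $J_i$ and is positive
somewhere in $J_i$. Therefore
\[
\int_{\Sn}\psi_i\cL[\psi_i]\,d\sigma=0,
\qquad
\cL[\psi_i]\not\equiv0.
\]
By self-adjointness, $\tilde\psi_i:=\psi_i+\varepsilon\cL[\psi_i]$ satisfies
\[
\int_{\Sn}\tilde\psi_i\cL[\tilde\psi_i]\,d\sigma
=2\varepsilon\int_{\Sn}\cL[\psi_i]^2\,d\sigma+O(\varepsilon^2)>0
\]
for small $\varepsilon>0$. The supports of $\tilde\psi_1$ and $\tilde\psi_2$
are disjoint, so \eqref{eq:quadratic} is positive definite on their span. This
remains true when $u$ is replaced by $u+\delta$ for small $\delta>0$. The
latter function has $r,s>0$, and Lemma~\ref{lem:bifurcation} applies to it.
\end{proof}

\subsection{Conclusion of the proof}
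\label{sec:proof-b}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\phi(t):=\sum_j\alpha_jt^j$ have degree $q$. After a change of sign, we
may assume that $\alpha_q>0$. Let $\rho$ be the least non-negative number such
that
\[
\beta_j:=\frac{\phi^{(j)}(\rho)}{j!}\geq0\qquad\text{for all }1\leq j\leq n.
\]
It exists because these inequalities define a closed set containing all large
numbers. Note that $\beta_q=\alpha_q>0$. The identity
$E_j(\rho I+H)=\sum_i\binom ji\rho^{j-i}E_i(H)$ gives
\[
\cF_\alpha(\tau[\rho+u])=\phi(\rho)+\cF_\beta(\tau[u]).
\]
Hence, if $(\beta,\rho)$ is non-unique, then $\rho+u_1$ and $\rho+u_2$ are the
support functions of two bodies with the required properties.

If $\beta$ is not admissible, we conclude by Lemma~\ref{lem:nonadmissible}.
Suppose that $\beta$ is admissible. Then $\beta\neq\alpha$, so $\rho>0$. By the
minimality of $\rho$, one of $\beta_1,\ldots,\beta_{q-1}$ vanishes. As $\beta$
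has no internal zeros, it follows that $\beta_1=0$. If also $\beta_2=0$, we
conclude by Lemma~\ref{lem:degenerate}. If $\beta_2>0$, then $\phi$ has a
strict local minimum at $\rho$. So $\phi(\rho_1)=\phi(\rho_2)$ for some
$0<\rho_1<\rho<\rho_2$, and the balls $\rho_1\bbB$ and $\rho_2\bbB$ satisfy
\eqref{eq:main}.
\end{proof}

\section{The kernel of the linearized operator}
\label{sec:kernel}

Let $\mathcal H_1$ be the space of restrictions of linear functions to $\Sn$.
It lies in the kernel of every $\cL_\alpha(h)$. In \cite[Sec.~5]{CM} it is
shown to be the whole kernel when $\tau[h]>0$ and $\alpha$ is log-concave with
no internal zeros. Our arguments give the full range of non-negative
coefficients for which this holds.

\begin{prop}
Let $\alpha\in\bbR^n_{\geq0}\setminus\{0\}$. Then
$\ker\cL_\alpha(h)=\mathcal H_1$ for all $h\in C^\infty(\Sn)$ with $\tau[h]>0$
if and only if $\alpha$ is admissible.
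\end{prop}

\begin{proof}
Let $\alpha$ be admissible, let $h=h_M$, and suppose that
$\cL_\alpha(h)[\psi]=0$. By \eqref{eq:L-V},
$\cV_{\alpha,M}(\psi,M)=\cV_{\alpha,M}(\psi,\psi)=0$.
Proposition~\ref{prop:key} then gives $Q_{p,M}(\psi,\cdot)=0$, where $p$ is the
least index with $\alpha_p>0$. Thus $\psi$ lies in the kernel of the
linearization of the single function $E_p$. That kernel is $\mathcal H_1$, by
the classical equality case of the Alexandrov--Fenchel inequality for smooth
bodies; see \cite[Sec.~7.6]{Schneider14} or \cite[Sec.~5]{CM}.

If $\alpha$ is not admissible, apply the proofs of
Lemmas~\ref{lem:nonadmissible} and \ref{lem:bifurcation} with $\beta=\alpha$
and $\rho=0$. They give a path $u_t$ with $\tau[u_t]>0$ along which
$\Lambda_2(t)$ changes sign. At a zero of $\Lambda_2$, the kernel of
$\cL_\alpha(u_t)$ contains a non-zero even function, which does not belong to
$\mathcal H_1$.
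\end{proof}

\end{document}
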